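\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
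\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\unr}{\mathrm{unr}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Prescribing Tate--Shafarevich groups]{Prescribing Tate--Shafarevich groups of modular forms and their symmetric powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime, and let $f$ be a newform with trivial character whose $p$-adic Galois representation has large image. We show that $f$ is a $p$-adic limit of newforms whose Bloch--Kato Tate--Shafarevich group is any prescribed finite module of the form $M\oplus M$. The groups of the odd symmetric powers of degree less than $p$ can be prescribed independently. In particular, every finite symplectic $p$-group is a primary component of the Tate--Shafarevich group of an absolutely simple modular abelian variety over $\mathbb{Q}$.
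\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main result}

Fix an odd prime $p$, a finite extension $E/\Q_p$ with ring of integers $\cO$ and uniformizer $\varpi$, and an embedding of $\overline\Q\subset\mathbb{C}$ into $\overline{E}$. A \emph{newform} will mean a normalized cuspidal newform $f$ of even weight $k\geq2$ for some $\Gamma_0(N)$, with Fourier coefficients in $\cO$. We twist its Galois representation
\[\rho_f\colon G_\Q\to\GL_2(\cO)\]
so that $\det\rho_f$ is the cyclotomic character $\chi$. All newforms below are residually irreducible, so the choice of lattice is immaterial.

Put $\cD=\{1,3,\dots,p-2\}$. For $d\in\cD$, the lattice
\[T^d_f\coloneqq\Sym^d\rho_f\otimes\chi^{(1-d)/2}\]
carries a perfect alternating pairing with values in $\cO(1)$. Let $\Sel_d(f)=\rH^1_f(\Q,T_f^d\otimes E/\cO)$ be its Bloch--Kato Selmer group \cite{BK90}, and let $r_d(f)$ be the corank. The quotient $\Sha_d(f)$ of $\Sel_d(f)$ by its divisible part is the \emph{Tate--Shafarevich group}. Flach's generalization of the Cassels--Tate pairing \cite{Fla90} is perfect and alternating on $\Sha_d(f)$. Hence
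\begin{equation}\label{eq:flach}
\Sel_d(f)\simeq(E/\cO)^{r_d(f)}\oplus M\oplus M
\end{equation}
for some finite $\cO$-module $M$.

The inverse problem asks which modules $M$ occur. For elliptic curves, the conjectures of \cite{BKLPR} predict that all of them do. We solve the inverse problem for newforms, in an arbitrarily small $p$-adic neighborhood of any $f$ with the following property.

\begin{assumption}\label{as:image}
The image of $\rho_f$ contains $\SL_2(\cO)$.
\end{assumption}

\begin{theorem}\label{th:main}
Let $f$ be a newform of weight $k$ and level $N$ satisfying Assumption \ref{as:image}, and let $m\geq1$. For each $d\in\cD$, choose a finite $\cO$-module $M_d$ and an integer $\epsilon_d\in\{0,1\}$, in such a way that the parity of $\epsilon_d-r_d(f)$ does not depend on $d$. Then there are infinitely many newforms $g$ of weight $k$ such that
\begin{enumerate}
\item the level of $g$ is $N$ times a square-free integer prime to $Np$;
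\item $\rho_g\equiv\rho_f\pmod{\varpi^m}$;
\item for every $d\in\cD$, we have $r_d(g)=\epsilon_d$ and $\Sha_d(g)\simeq M_d\oplus M_d$.
\end{enumerate}
\end{theorem}

The parity condition restricts only the coranks. For a single $d$, both values of $\epsilon_d$ are allowed. In weight two we obtain a statement about the classical Tate--Shafarevich group.

\begin{corollary}\label{co:main}
Let $p$ be an odd prime and $M$ a finite abelian $p$-group. There are infinitely many pairwise non-isogenous, semistable, absolutely simple modular abelian varieties $A$ over $\Q$, each with a prime $\mathfrak{p}$ of $\End(A)$ satisfying $\End(A)_\mathfrak{p}=\Z_p$, such that $A(\Q)$ is finite and
\[\Sha(A/\Q)[\mathfrak{p}^\infty]\simeq M\oplus M.\]
\end{corollary}

\begin{remark}
If $f$ has neither complex multiplication nor inner twists, then Assumption \ref{as:image} holds for all but finitely many completions $E$ of its coefficient field \cite{Rib85}. Theorem \ref{th:main} has no local hypothesis: $p$ may divide $N$ or be smaller than $k$, and $E$ may be ramified.
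\end{remark}

\begin{remark}
For elliptic curves over $\Q$, the group $\Sha[p]$ has been shown to be unbounded for $p\leq7$ and $p=13$; see \cite{Cas64,Mat07}. For $p=2$, Smith \cite{Smi17} determined the distribution of $2^\infty$-Selmer groups in certain families of quadratic twists. For general $p$, Kloosterman \cite{Klo03} made $\Sha[p]$ large over varying number fields. Over $\Q$, Shnidman and Weiss \cite{SW21} found absolutely simple abelian varieties with $\Sha[p]\neq0$, using Eisenstein quotients of modular Jacobians, and Flynn and Shnidman \cite{FS22} found absolutely simple ones with $\Sha[p]$ arbitrarily large. These constructions bound $\Sha[p]$ from below and do not determine the primary component. In higher weight, Dummigan, Stein and Watkins \cite{DSW03} constructed nonzero elements in examples, assuming the Beilinson--Bloch conjecture.

We do not control the dimension of $A$ in Corollary \ref{co:main}, nor the components of $\Sha(A/\Q)$ at the other primes of $\End(A)$. In particular, we do not solve the inverse problem for elliptic curves.
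\end{remark}

\begin{remark}
The proof is by level raising, at primes modeled on the admissible primes of Bertolini and Darmon \cite{BD05}. The effect of one such prime on a Selmer group is known from \cite{MR04,How06}, and level raising has been used to change residual Selmer groups in \cite{Zha14,LL16}. A large residual Selmer group, however, does not distinguish a large rank from a large Tate--Shafarevich group.

We therefore work modulo a high power of $\varpi$, with primes of two signs. The positive primes present each Selmer group by an alternating matrix, as in the model of \cite{BKLPR}, and we show that all entries of all these matrices can be chosen freely. The negative primes produce the form $g$, and no odd symmetric power has local cohomology at them.

The lifting method goes back to Ramakrishna \cite{Ram02}; see \cite{CP13,KR14} for congruences modulo prime powers. Theorem \ref{th:raising} is a variant of the relative lifting theorem of Fakhruddin, Khare and Patrikis \cite{FKP21}, and its proof follows their strategy. We give the proof in full because we need to dictate the Frobenius elements at the auxiliary primes, for every odd $p$.
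\end{remark}

\subsection{Outline of the article}

In \S\ref{s:local}, we place each local representation of $f$ in a smooth family, and show that the Bloch--Kato conditions modulo $\varpi^\nu$ are constant near the center of the family.

In \S\ref{s:raising}, we prove the level raising theorem modulo $\varpi^m$ (Theorem \ref{th:raising}).

In \S\ref{s:selmer}, we compute the Selmer groups of the raised form in terms of alternating matrices, prescribe these matrices, and deduce the main results.

\subsection{Notation and conventions}

\begin{itemize}
\item For a prime $v$, we write $G_v\subset G_\Q$ for a decomposition group and $\Fr_v$ for an arithmetic Frobenius element. Since $p$ is odd, $\rH^1(\mathbb{R},-)$ vanishes on all modules below.

\item A \emph{lattice} is a finite free $\cO$-module $X$ with a continuous Galois action. Put $X_j=X/\varpi^jX$ and $X^*=\Hom(X,\cO(1))$. For $j\leq i$, we embed $X_j$ in $X_i$ through multiplication by $\varpi^{i-j}$. If $\rH^0(\Q,X_1)=0$, this identifies $\rH^1(\Q,X_j)$ with $\rH^1(\Q,X_i)[\varpi^j]$.

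\item We write $\len$ and $\rk$ for length and rank over $\cO$. A submodule is \emph{saturated} if the quotient by it is torsion free.

\item For a representation $\sigma$ of rank two, $\ad\,\sigma$ is the module of matrices of trace zero. The trace form identifies $(\ad\,\sigma)^*$ with $(\ad\,\sigma)(1)$.

\item We write $\langle\;,\;\rangle_v$ for the local Tate pairing. By \emph{reciprocity} we mean the identity $\sum_v\langle x,y\rangle_v=0$ for global classes $x,y$.

\item By \emph{Poitou--Tate duality} we mean the following \cite[Theorem 2.3.4]{MR04}. If $\cF\subset\cF'$ are Selmer structures on $X_j$, then the images of $\rH^1_{\cF'}(\Q,X_j)$ in $\bigoplus_v\cF'_v/\cF_v$ and of $\rH^1_{\cF^\perp}(\Q,X_j^*)$ in $\bigoplus_v\cF_v^\perp/\cF_v'^\perp$ are exact annihilators of each other.
\end{itemize}

From now on, $f$ is as in Theorem \ref{th:main}. We abbreviate $\rho=\rho_f$, $T^d=T_f^d$ and $\ad=\ad\,\rho$. The image of $\rho$ is
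\[\cG\coloneqq\{x\in\GL_2(\cO)\mid\det x\in\Z_p^\times\}.\]

\section{Local conditions in families}\label{s:local}

\subsection{Saturated local conditions}

Let $X$ be a lattice for $G_v$. For a submodule $\Lambda\subset\rH^1(\Q_v,X)$, denote by $\Lambda_j$ its image in $\rH^1(\Q_v,X_j)$. We recall some standard facts; compare \cite[Lemma 3.7.1]{MR04}.

\begin{lemma}\label{le:saturated}
Suppose that $\Lambda$ is saturated.
\begin{enumerate}
\item For $j\leq i$, the preimage of $\Lambda_i$ in $\rH^1(\Q_v,X_j)$ is $\Lambda_j$. So is the preimage of the submodule $\Lambda\otimes E/\cO$ of $\rH^1(\Q_v,X\otimes E/\cO)$.
\item We have $\len\Lambda_j-\len\rH^0(\Q_v,X_j)=j\cdot(\rk\Lambda-\rk\rH^0(\Q_v,X))$.
\item The annihilator of $\Lambda_j$ is $(\Lambda^\perp)_j$, where $\Lambda^\perp\subset\rH^1(\Q_v,X^*)$ is the annihilator of $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), suppose that $x\in\rH^1(\Q_v,X_j)$ and $\lambda\in\Lambda$ have the same image in $\rH^1(\Q_v,X_i)$. Then $\lambda$ dies in $\rH^1(\Q_v,X_{i-j})$, so $\lambda=\varpi^{i-j}\lambda'$ with $\lambda'\in\Lambda$. The difference $x-\lambda'$ comes from $\rH^0(\Q_v,X_{i-j})$, hence from the torsion of $\rH^1(\Q_v,X)$, which lies in $\Lambda$. Thus $x\in\Lambda_j$. The opposite inclusion is clear, and the second assertion follows on letting $i$ grow.

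For (2), put $t=\len\rH^1(\Q_v,X)[\varpi^j]$. By saturation, $\Lambda_j=\Lambda/\varpi^j\Lambda$ has length $j\rk\Lambda+t$. By the long exact sequence, $\rH^0(\Q_v,X_j)$ has length $j\rk\rH^0(\Q_v,X)+t$.

For (3), the annihilator of $\Lambda$ in $\rH^1(\Q_v,X^*\otimes E/\cO)$ is dual to a torsion free module. It is therefore divisible, and equals $\Lambda^\perp\otimes E/\cO$. Now apply (1) to $\Lambda^\perp$.
\end{proof}

The Bloch--Kato condition $\rH^1_f(\Q_v,X)$ is the preimage of $\rH^1_f(\Q_v,X\otimes E)$, so it is saturated. Suppose that $X\simeq X^*$, and that $X$ is de Rham if $v=p$. By \cite[Proposition 3.8]{BK90} and Lemma \ref{le:saturated} (3),
\begin{equation}\label{eq:selfdual}
\rH^1_f(\Q_v,X)_j\text{ is its own annihilator in }\rH^1(\Q_v,X_j).
\end{equation}
If $v\neq p$ and $X$ is unramified, then $\rH^1_f(\Q_v,X)_j$ is the unramified subgroup $\rH^1_\unr(\Q_v,X_j)$.

\begin{lemma}\label{le:pure}
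Let $g$ be a newform and $V=T^d_g\otimes E$. Then $\rH^1(\Q_v,V)=0$ for $v\neq p$, and every de Rham class in $\rH^1(\Q_p,V)$ lies in $\rH^1_f(\Q_p,V)$.
\end{lemma}

\begin{proof}
By Deligne's bound and local-global compatibility \cite{Car86,Sai97}, the Weil--Deligne representation of $\rho_g$ at every prime is pure of weight $-1$. The same then holds for $V$, so Frobenius has no eigenvalue $1$ on the kernel of the monodromy operator.

For $v\neq p$ this gives $\rH^0(\Q_v,V)=0$, and we conclude by self-duality and the Euler characteristic formula. For $v=p$ it gives $D_{\mathrm{cris}}(V)^{\varphi=1}=0$, and we conclude by self-duality and \cite[Corollary 3.8.4]{BK90}.
\end{proof}

\subsection{Charts}

\begin{definition}[Chart]
A \emph{chart} at $v$ is a continuous homomorphism
\[\rho_v\colon G_v\to\GL_2(\cO[[t_1,\dots,t_s]])\]
of determinant $\chi$. We write $\rho_v(t)$ for its specialization at $t\in(\varpi\cO)^s$. Let $\Lambda_v$ be the submodule of $\rH^1(\Q_v,\ad\,\rho_v(0))$ spanned by the cocycles $(\partial\rho_v/\partial t_i)(0)\cdot\rho_v(0)^{-1}$, and let $\widetilde\Lambda_v$ be its saturation. The chart is \emph{balanced} if
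\[\rk\Lambda_v-\rk\rH^0(\Q_v,\ad\,\rho_v(0))=\delta_v,\]
where $\delta_p=1$ and $\delta_v=0$ for $v\neq p$.
\end{definition}

\begin{proposition}\label{pr:chart}
For every $v\mid Np$, there is a balanced chart with $\rho_v(0)=\rho|_{G_v}$ such that
\begin{enumerate}
\item if $v=p$, every $\rho_v(t)$ is potentially semistable with the Hodge--Tate weights of $\rho$;
\item every $\rho_v(t)$ has the same inertial type and the same conductor as $\rho|_{G_v}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the framed deformations of $\rho|_{G_v}\bmod\varpi$ with determinant $\chi$ and with the inertial type of $\rho|_{G_v}$. When $v=p$, require them to be potentially semistable with the weights of $\rho$. Let $\mathfrak{X}$ be the rigid generic fiber of the corresponding ring. We use the following results; see \cite[\S3]{BG19}, and also \cite{Kis08,All16}.
\begin{itemize}
\item The space $\mathfrak{X}$ has pure dimension $s=3+\delta_v$.
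\item The locus where the monodromy operator vanishes is a union of irreducible components.
\item A point is smooth if its Weil--Deligne representation $W$ satisfies $\Hom(W,W(1))=0$.
\end{itemize}

By purity, $\rho|_{G_v}$ is a smooth $E$-point of $\mathfrak{X}$. It thus has a neighborhood that is isomorphic to a closed unit polydisc centered at this point and that meets only one irreducible component. The entries of the universal deformation are bounded by $1$, so its restriction to the polydisc is a chart. In rank two, the conductor depends only on the inertial type and on whether the monodromy operator vanishes. This gives (1) and (2).

The tangent space at the center is a space of cocycles of dimension $3+\delta_v$. Since the deformation problem is stable under conjugation, it contains the coboundaries, which have dimension $3-\rk\rH^0(\Q_v,\ad)$. Hence the chart is balanced.
\end{proof}

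We fix such a chart for each $v\mid Np$, and put $T^d(t)=\Sym^d\rho_v(t)\otimes\chi^{(1-d)/2}$.

\subsection{Constancy of the Bloch--Kato condition}

\begin{proposition}\label{pr:constant}
For every $\nu\geq1$, there is an integer $m_0(\nu)\geq\nu$ such that
\[\rH^1_f(\Q_v,T^d(t))_\nu=\rH^1_f(\Q_v,T^d)_\nu\quad\text{inside }\rH^1(\Q_v,T^d_\nu)\]
for all $v\mid Np$, all $d\in\cD$ and all $t\equiv0\pmod{\varpi^{m_0(\nu)}}$.
\end{proposition}

\begin{proof}
Fix $v$ and $d$. By \eqref{eq:selfdual}, the two sides have the same length. Suppose that they differ for a sequence $t^{(i)}\to0$. The group $\rH^1(\Q_v,T^d_\nu)$ is finite. So after passing to a subsequence, there is a single class $x\notin\rH^1_f(\Q_v,T^d)_\nu$ that lifts to some $x_i\in\rH^1_f(\Q_v,T^d(t^{(i)}))$ for every $i$.

For each $j$, the image of $x_i$ in the finite group $\rH^1(\Q_v,T^d_j)$ is defined for large $i$. By a diagonal argument, we may assume that it is eventually constant for every $j$. The limit is a class $x_\infty\in\rH^1(\Q_v,T^d)$ lifting $x$. We obtain a contradiction by showing that $x_\infty\in\rH^1_f(\Q_v,T^d)$.

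For $v\neq p$, this follows from Lemma \ref{le:pure}. Let $v=p$, and let $\cE_i$ and $\cE_\infty$ be the extensions of $\cO$ defined by $x_i$ and $x_\infty$. By Proposition \ref{pr:chart}, all $T^d(t^{(i)})$ become semistable over one finite extension $L/\Q_p$. So do all $\cE_i$, because $x_i$ lies in $\rH^1_f$. Their Hodge--Tate weights do not depend on $i$.

A theorem of T.~Liu \cite{Liu07} states that a lattice for $G_L$ is semistable if each of its reductions modulo powers of $p$ is a subquotient of a semistable lattice with weights in a fixed interval. It applies to $\cE_\infty$, since $\cE_\infty/\varpi^j\simeq\cE_i/\varpi^j$ for large $i$. Thus $x_\infty$ is de Rham, and Lemma \ref{le:pure} finishes the proof.
\end{proof}

\section{Level raising modulo $\varpi^m$}\label{s:raising}

\subsection{Admissible primes}

The Lie algebra of $\SL_2(\cO)$ is semisimple over $\Q_p$ and has no invariants in $\ad\otimes E$. Hence $\rH^1(\cG,X\otimes E)=0$ for $X=\ad$ and $X=\ad(1)$. Since $\cG$ is a compact $p$-adic Lie group, $\rH^1(\cG,X)$ and $\rH^2(\cG,X)$ are finitely generated \cite{Laz65}. It follows that the length of $\rH^1(\cG,X_j)$ is bounded independently of $j$.

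\begin{notation}\label{no:constants}
Fix an integer $c$ such that $\varpi^c$ annihilates
\begin{itemize}
\item $\cO/p\cO$;
\item $\widetilde\Lambda_v/\Lambda_v$ for every $v\mid Np$;
\item $\rH^1(\cG,\ad_j)$ and $\rH^1(\cG,\ad_j(1))$ for every $j$.
\end{itemize}
Put $b=6c+2$. Let $m$ be any integer with $m\geq b$, and put $n=m+b$. Let $K$ be the field cut out by $\rho\bmod\varpi^n$. Choose a primitive root $a\in\Z$ modulo $p$, and define two elements of $\cG$ by
\[\tau_+=\diag(a,1),\qquad\tau_-=-\diag(1+p,1).\]
\end{notation}

\begin{definition}[Admissible prime]
A prime $\ell\nmid Np$, together with a choice of decomposition group, is \emph{admissible of sign $\pm$} if $\rho(\Fr_\ell)\equiv\tau_\pm\pmod{\varpi^n}$. We call it \emph{positive} or \emph{negative} accordingly.
\end{definition}

Taking determinants, we see that $\tau_\pm\equiv\pm\diag(\ell,1)\pmod{\varpi^n}$. In particular, $\ell-1$ divides $p$ in $\cO$ for both signs.

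\begin{construction}\label{co:chart}
Let $\ell$ be admissible of sign $\pm$, and let $\iota$ be a generator of tame inertia at $\ell$. Define a tamely ramified chart by
\[\rho_\ell(\Fr_\ell)=\pm y\begin{pmatrix}\ell&0\\0&1\end{pmatrix}y^{-1},\qquad
\rho_\ell(\iota)=y\begin{pmatrix}1&t_1\\0&1\end{pmatrix}y^{-1},\qquad
y=\begin{pmatrix}1&t_2\\t_3&1\end{pmatrix}.\]
Then $\rho_\ell(0)\equiv\rho|_{G_\ell}\pmod{\varpi^n}$ and $\ad\,\rho_\ell(0)=\cO(1)\oplus\cO\oplus\cO(-1)$. The derivatives in $t_2$ and $t_3$ are coboundaries. Thus $\Lambda_\ell$ is free on one class $\kappa_\ell$, which sends $\iota$ to $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, and the chart is balanced. The quotient $\widetilde\Lambda_\ell/\Lambda_\ell$ is the torsion of $\rH^1(\Q_\ell,\ad\,\rho_\ell(0))$, namely $(\cO/(\ell-1))^2$. So it too is annihilated by $\varpi^c$.
\end{construction}

For a finite set $Q$ of admissible primes, let $S(Q)$ be the union of $Q$ and the set of primes dividing $Np$. We now have a balanced chart at every $v\in S(Q)$.

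\begin{theorem}\label{th:raising}
Let $Q^+$ be a finite set of positive primes. There are a finite set $Q^-$ of negative primes and a newform $g$ of weight $k$ with the following properties, where $Q=Q^+\cup Q^-$.
\begin{enumerate}
\item The level of $g$ is $N\prod_{\ell\in Q}\ell$.
\item We have $\rho_g\equiv\rho\pmod{\varpi^m}$.
\item For $v\in S(Q)$, we have $\rho_g|_{G_v}=\gamma_v\rho_v(t_v)\gamma_v^{-1}$ for some $\gamma_v\equiv1$ and $t_v\equiv0$ modulo $\varpi^m$.
\end{enumerate}
\end{theorem}

\subsection{Adjoint Selmer groups}

Let $\cS_Q\subset\rH^1(\Q,\ad_b)$ consist of the classes that are unramified outside $S(Q)$ and lie in $(\widetilde\Lambda_v)_b$ for all $v\in S(Q)$. Let $\cS_Q^*\subset\rH^1(\Q,\ad_b(1))$ be the dual Selmer group.

\begin{lemma}\label{le:balance}
The $\cO$-modules $\cS_Q$ and $\cS^*_Q$ are isomorphic.
\end{lemma}

\begin{proof}
Neither $\ad_1$ nor $\ad_1(1)$ has $G_\Q$-invariants. Let $j\leq b$. By Lemma \ref{le:saturated} (1, 3), the modules $\cS_Q[\varpi^j]$ and $\cS_Q^*[\varpi^j]$ are the Selmer and dual Selmer groups of $\ad_j$ for the conditions $(\widetilde\Lambda_v)_j$. By the Greenberg--Wiles formula \cite[Proposition 2.3.5]{MR04}, their lengths differ by
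\[\sum_{v\in S(Q)}\left(\len(\widetilde\Lambda_v)_j-\len\rH^0(\Q_v,\ad_j)\right)-\len\rH^0(\mathbb{R},\ad_j).\]
The sum equals $j$ by Lemma \ref{le:saturated} (2), as the charts are balanced. The last term also equals $j$, as $\rho$ is odd. Hence the lengths agree for all $j\leq b$.
\end{proof}

\begin{lemma}\label{le:decrease}
If $\varpi^{5c+1}\cS^*_Q\neq0$, then there is a negative prime $\ell\notin Q$ with $\len\cS^*_{Q\cup\{\ell\}}<\len\cS^*_Q$.
\end{lemma}

\begin{proof}
Let $e\geq5c+2$ be the least integer with $\varpi^e\cS^*_Q=0$. By Lemma \ref{le:balance}, we can choose classes in $\cS_Q$ and in $\cS_Q^*$ that are not annihilated by $\varpi^{e-1}$. Represent them by cocycles $h$ and $\psi$.

\emph{Step 1.} We choose $\ell$. Define $\alpha,\beta\colon G_\Q\to\cO_b$ through matrix entries:
\[\alpha(x)=\varpi^{e-c-1}h(x)_{11},\qquad\beta(x)=\varpi^{e-c-1}\psi(x)_{21}.\]
By Notation \ref{no:constants}, the kernel of restriction to $G_K$ is annihilated by $\varpi^c$. Thus $\varpi^{e-c-1}h(G_K)$ and $\varpi^{e-c-1}\psi(G_K)$ are nonzero subgroups, stable under conjugation by $\SL_2(\cO)$. The conjugates of any one matrix entry span the dual of $\ad$, because $\ad_1$ is irreducible. Therefore $\alpha$ and $\beta$ restrict to nonzero homomorphisms on $G_K$.

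Take $x_0\in G_\Q$ with $\rho(x_0)=\tau_-$. For $x\in G_K$ we have $\alpha(xx_0)=\alpha(x)+\alpha(x_0)$, and this vanishes on a subset of $G_K$ of measure at most $1/p$. The same holds for $\beta$. As $2/p<1$, both are nonzero at some $xx_0$. By the Chebotarev density theorem, there is a negative prime $\ell\notin Q$ with $\alpha(\Fr_\ell)\neq0$ and $\beta(\Fr_\ell)\neq0$.

\emph{Step 2.} We bound the kernel and the image of the map
\[\cS^*_{Q\cup\{\ell\}}\to\rH^1(\Q_\ell,\ad_b(1))/\rH^1_\unr(\Q_\ell,\ad_b(1)).\]
An element of the kernel lies in $\cS^*_Q$ and is orthogonal to $\kappa_\ell$. Up to a unit, $\langle\kappa_\ell,\psi\rangle_\ell$ equals $\tr(\kappa_\ell(\iota)\psi(\Fr_\ell))=\psi(\Fr_\ell)_{21}$, which generates a module of length at least $e-c$. So the kernel has length at most $\len\cS_Q^*-(e-c)$.

The target is dual to
\[\rH^1_\unr(\Q_\ell,\ad_b)=\ad_b/(\tau_--1)\ad_b\simeq\cO_b\oplus(\cO/p\cO)^2,\]
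which has length at most $b+2c$. The first coordinate is the diagonal entry, so $h$ generates a submodule of length at least $e-c$. By reciprocity, the image is orthogonal to $h$. So the image has length at most $b+2c-(e-c)$.

Adding the two bounds gives $\len\cS^*_{Q\cup\{\ell\}}-\len\cS^*_Q\leq b+4c-2e\leq-2$.
\end{proof}

\subsection{Proof of Theorem \ref{th:raising}}

We use the following case of the Fontaine--Mazur conjecture.

\begin{theorem}[\cite{Kis09,Pas15,HT15,Tun21}]\label{th:FM}
Let $p$ be odd. Let $\sigma\colon G_\Q\to\GL_2(\cO)$ be continuous, odd, unramified outside finitely many primes, and potentially semistable at $p$ with distinct Hodge--Tate weights. Suppose that $\sigma\bmod\varpi$ is modular and is absolutely irreducible on $G_{\Q(\mu_p)}$. Then a Tate twist of $\sigma$ is attached to a cuspidal eigenform.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:raising}]
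Starting from $Q^+$ and applying Lemma \ref{le:decrease} repeatedly, we find $Q^-$ such that $\varpi^{5c+1}\cS^*_Q=0$. Put $S=S(Q)$, and let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $S\cup\{\infty\}$.

\emph{Step 1.} We define obstruction modules. For $i\leq b$, let $\rH^2_c(G_S,\ad_i)$ be the cohomology with compact support. A class is represented by a tuple $(z,(y_v)_{v\in S})$, where $z$ is a $2$-cocycle on $G_S$ and $y_v$ is a $1$-cochain on $G_v$ with $\mathrm{d}y_v=z|_{G_v}$. This group is dual to $\rH^1(G_S,\ad_i(1))$, and the natural map $\rH^1(\Q_v,\ad_i)\to\rH^2_c(G_S,\ad_i)$ is dual to localization \cite[\S5.4]{Nek06}. Put
\[\Ob_i=\rH^2_c(G_S,\ad_i)\Big/\sum_{v\in S}\operatorname{im}(\Lambda_v)_i.\]
Its dual $\Ob_i^\vee$ consists of the classes in $\rH^1(G_S,\ad_i(1))$ that are orthogonal to every $\Lambda_v$.

Since $\varpi^c\widetilde\Lambda_v\subset\Lambda_v$, we have $\varpi^c\Ob_b^\vee\subset\cS^*_Q$. Hence $\Ob_b^\vee$ is annihilated by $\varpi^{6c+1}=\varpi^{b-1}$. Each of its elements therefore comes from $\rH^1(G_S,\ad_{b-1}(1))$, and there it is again orthogonal to every $\Lambda_v$. Dually,
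\begin{equation}\label{eq:injective}
\text{the reduction map }\Ob_b\to\Ob_{b-1}\text{ is injective.}
\end{equation}

\emph{Step 2.} A \emph{solution modulo $\varpi^j$} is a tuple $(\sigma,(\gamma_v,t_v)_{v\in S})$ satisfying
\[\sigma|_{G_v}=\gamma_v\rho_v(t_v)\gamma_v^{-1}\qquad(v\in S).\]
Here $\sigma\colon G_S\to\GL_2(\cO_j)$ is a continuous homomorphism of determinant $\chi$, we have $\gamma_v\in\SL_2(\cO_j)$, and $t_v$ has coordinates in $\varpi\cO_j$. We always take $j\geq m$, and require the tuple to be congruent to $(\rho,(1,0)_v)$ modulo $\varpi^m$. The tuple $(\rho,(1,0)_v)$ is itself a solution modulo $\varpi^n$.

Take a solution modulo $\varpi^j$, and let $i\leq b$. Since $i\leq m\leq j$, the kernel of $\SL_2(\cO_{j+i})\to\SL_2(\cO_j)$ is $\ad_i$ as a $G_S$-module. Choose lifts $\tilde\gamma_v$ and $\tilde t_v$ modulo $\varpi^{j+i}$, and a continuous set-theoretic lift $\tilde\sigma$ of determinant $\chi$. Then
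\[z(x,x')=\tilde\sigma(x)\tilde\sigma(x')\tilde\sigma(xx')^{-1},\qquad
y_v=\tilde\sigma|_{G_v}\cdot\left(\tilde\gamma_v\rho_v(\tilde t_v)\tilde\gamma_v^{-1}\right)^{-1}\]
define a class in $\rH^2_c(G_S,\ad_i)$. The chosen lifts form a solution exactly when $z$ and all $y_v$ are trivial.

Changing $\tilde\sigma$ and the $\tilde\gamma_v$ alters $(z,(y_v))$ by an arbitrary coboundary. Since $t_v\equiv0$ and $\gamma_v\equiv1$ modulo $\varpi^i$, Taylor's formula shows that changing $\tilde t_v$ alters $y_v$ by an arbitrary linear combination of the cocycles spanning $\Lambda_v$. We thus obtain a well-defined class in $\Ob_i$, compatible with reduction in $i$. It vanishes if and only if the solution lifts modulo $\varpi^{j+i}$.

\emph{Step 3.} By \eqref{eq:injective}, a solution modulo $\varpi^j$ that lifts modulo $\varpi^{j+b-1}$ also lifts modulo $\varpi^{j+b}$. Put $\xi_n=(\rho,(1,0)_v)$. Given a solution $\xi_i$ modulo $\varpi^i$ with $i\geq n$, apply this to its reduction modulo $\varpi^{i-b+1}$. We get a solution $\xi_{i+1}$ modulo $\varpi^{i+1}$ with $\xi_{i+1}\equiv\xi_i\pmod{\varpi^{i-b+1}}$. The sequence $(\xi_i)$ converges uniformly to a solution $(\sigma,(\gamma_v,t_v))$ over $\cO$, which is congruent to $\xi_n$ modulo $\varpi^m$.

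\emph{Step 4.} By Proposition \ref{pr:chart} (1) and Assumption \ref{as:image}, Theorem \ref{th:FM} applies to $\sigma$. In view of its determinant, its weights and its traces, we have $\sigma=\rho_g$ for a newform $g$ of weight $k$ with trivial character and coefficients in $\cO$. This gives (2) and (3).

For $\ell\in Q$, the first coordinate of $t_\ell$ is nonzero. Otherwise $\rho_g$ would be unramified at $\ell$ with a Frobenius eigenvalue $\pm1$, contrary to Deligne's bound. Hence the conductor exponent of $\rho_g$ at $\ell$ is $1$. Now (1) follows from Proposition \ref{pr:chart} (2) and local-global compatibility.
\end{proof}

\section{Prescribing Selmer groups}\label{s:selmer}

In this section we fix $\nu\geq1$, and suppose that the integer $m$ of Notation \ref{no:constants} is at least $m_0(\nu)$.

\subsection{Selmer groups of the raised form}

Let $w_i$, for $(1-d)/2\leq i\leq(1+d)/2$, be the monomial basis of $T^d$, indexed so that $\tau_+w_i=a^iw_i$. The pairing on $T^d$ matches $w_i$ with $w_{1-i}$.

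Let $\ell$ be a positive prime and $j\leq\nu$. As a $G_\ell$-module, $T^d_j$ is the direct sum of the lines $\cO_jw_i\simeq\cO_j(i)$. Both $|i|$ and $|i-1|$ are less than $p-1$, and $\ell$ is a primitive root modulo $p$. So in this range, $\cO_1(i)$ has no $G_\ell$-cohomology unless $i\in\{0,1\}$. Therefore
\[\rH^1(\Q_\ell,T^d_j)=\rH^1(\Q_\ell,\cO_jw_0)\oplus\rH^1(\Q_\ell,\cO_jw_1).\]
The summands are isotropic and free of rank one over $\cO_j$, and the first is the unramified subgroup. Let $u_\ell(x)$ be the coefficient of $w_0$ in $x(\Fr_\ell)$; it is a coordinate on the first summand. The local pairing is perfect and symmetric, so there is a unique coordinate $s_\ell$ on the second summand with
\begin{equation}\label{eq:hyperbolic}
\langle x,x'\rangle_\ell=u_\ell(x)s_\ell(x')+s_\ell(x)u_\ell(x').
\end{equation}

\begin{definition}
For a finite set $P$ of positive primes, let $\Sel_P(T^d_j)$ consist of the classes $x\in\rH^1(\Q,T^d_j)$ that satisfy $u_\ell(x)=0$ for $\ell\in P$ and lie in $\rH^1_f(\Q_v,T^d)_j$ for $v\notin P$.
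\end{definition}

This Selmer structure is self-dual by \eqref{eq:selfdual} and \eqref{eq:hyperbolic}. Since $\rH^0(\Q,T^d_1)=0$, Lemma \ref{le:saturated} (1) gives
\begin{equation}\label{eq:torsion}
\Sel_P(T^d_\nu)[\varpi]=\Sel_P(T^d_1),\qquad\Sel_\emptyset(T^d_1)=\Sel_d(f)[\varpi].
\end{equation}

\begin{proposition}\label{pr:compare}
Let $Q^+$ and $g$ be as in Theorem \ref{th:raising}. Then $\Sel_d(g)[\varpi^\nu]=\Sel_{Q^+}(T^d_\nu)$ for all $d\in\cD$.
\end{proposition}

\begin{proof}
By Lemma \ref{le:saturated} (1), the left side is the Selmer group of $(T^d_g)_\nu=T^d_\nu$ for the conditions $\rH^1_f(\Q_v,T^d_g)_\nu$. We compare the conditions prime by prime.

For $v\notin S(Q)$, both are the unramified condition. For $v\mid Np$, they agree by Theorem \ref{th:raising} (3) and Proposition \ref{pr:constant}.

For $\ell\in Q^-$, the element $\Fr_\ell$ acts on $T^d_1$ by $-1$, because $d$ is odd. Hence $\rH^0(\Q_\ell,T^d_\nu)=0$. By self-duality and the Euler characteristic formula, $\rH^1(\Q_\ell,T^d_\nu)=0$.

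Let $\ell\in Q^+$. By Theorem \ref{th:raising} (3), the lattice $T^d_g$ has a $G_\ell$-stable saturated sublattice $F$ that lifts $\bigoplus_{i\geq1}\cO_\nu w_i$ and has graded pieces $\cO(i)$ with $i\geq1$. Only the piece $\cO(1)$ has cohomology. Thus $\rH^2(\Q_\ell,F)=\cO$ is torsion free, and $\rH^1(\Q_\ell,F)$ surjects onto $\rH^1(\Q_\ell,F_\nu)=\ker u_\ell$. By Lemma \ref{le:pure}, we have $\rH^1_f(\Q_\ell,T^d_g)=\rH^1(\Q_\ell,T^d_g)$. Hence $\rH^1_f(\Q_\ell,T^d_g)_\nu$ contains $\ker u_\ell$. Each of the two is its own annihilator, so they are equal.
\end{proof}

\subsection{Choice of the positive primes}

\begin{lemma}\label{le:algebra}
The map $\Z_p[\cG]\to\prod_{d\in\cD}\End_\cO(T^d)$ is surjective.
\end{lemma}

\begin{proof}
The representations $\Sym^d\F_p^2$ of $\SL_2(\F_p)$ with $d<p$ are absolutely irreducible and pairwise distinct. By Nakayama's lemma, the image therefore contains $\prod_d\mathrm{Mat}_{d+1}(\Z_p)$. So it equals $\prod_d\mathrm{Mat}_{d+1}(R_d)$ for certain $\Z_p$-subalgebras $R_d\subset\cO$. For $x\in\cO$, the matrix of $\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ on $T^d$ has an entry $dx$. As $d$ is a unit, $R_d=\cO$.
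\end{proof}

Call a finite family of classes in $\rH^1(\Q,T^d_j)$ \emph{free} if their restrictions to $G_K$ jointly define a surjection from $G_K$ onto the corresponding power of $T^d_j$.

\begin{lemma}\label{le:chebotarev}
Let $j\leq\nu$. For each $d\in\cD$, let a free family in $\rH^1(\Q,T^d_j)$ be given, possibly empty. Then there are infinitely many positive primes $\ell$ at which $u_\ell$ takes arbitrarily prescribed values on all members of all these families.
\end{lemma}

\begin{proof}
Represent the classes by cocycles $x_\alpha$. Their joint image on $G_K$ is a $\Z_p[\cG]$-module. By Lemma \ref{le:algebra}, it is the product over $d$ of its projections, so it is everything. Take $y_0\in G_\Q$ with $\rho(y_0)=\tau_+$. Since $x_\alpha(yy_0)=x_\alpha(y)+x_\alpha(y_0)$ for $y\in G_K$, the values $x_\alpha(yy_0)$ can be prescribed. Apply the Chebotarev density theorem to $yy_0$.
\end{proof}

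\begin{lemma}\label{le:kill}
There are a finite set $P_0$ of positive primes and a positive prime $\ell_0\notin P_0$ with the following property. For every $d\in\cD$, one of the two sets $P_0$ and $P_0\cup\{\ell_0\}$, which we denote by $P_d$, satisfies
\[\Sel_{P_d}(T^d_\nu)=0,\qquad|P_d|\equiv r_d(f)\pmod2.\]
\end{lemma}

\begin{proof}
Let $P$ be a finite set of positive primes and $\ell\notin P$ a positive prime. Drop the condition at $\ell$ from $\Sel_P(T^d_1)$. By Poitou--Tate duality, the image of the resulting group in $\rH^1(\Q_\ell,T^d_1)$ is its own annihilator. By \eqref{eq:hyperbolic}, it is one of the two coordinate axes. Hence
\[\dim\Sel_{P\cup\{\ell\}}(T^d_1)-\dim\Sel_P(T^d_1)=
\begin{cases}-1&\text{if }u_\ell\text{ is nonzero on }\Sel_P(T^d_1),\\+1&\text{otherwise.}\end{cases}\]
Together with \eqref{eq:flach} and \eqref{eq:torsion}, this gives $\dim\Sel_P(T^d_1)\equiv r_d(f)+|P|\pmod2$.

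The central element $-1$ of $\Gal(K/\Q)$ acts on $T^d_1$ by $-1$, so $\rH^1(\Gal(K/\Q),T^d_1)=0$. By Lemma \ref{le:algebra}, every nonzero class in $\rH^1(\Q,T^d_1)$ is thus a free family by itself. Lemma \ref{le:chebotarev} then provides one prime $\ell$ that lowers the dimension for all $d$ with $\Sel_P(T^d_1)\neq0$.

Repeating this, we reach a set $P_0$ for which all dimensions are at most $1$. One more step gives a prime $\ell_0$ that kills the groups of dimension $1$. The lemma follows from \eqref{eq:torsion}.
\end{proof}

\begin{lemma}\label{le:matrix}
Let $d\in\cD$, and let $R$ be a finite set of positive primes disjoint from $P_d$.
\begin{enumerate}
\item For $\ell\in R$, there is a unique class $x^d_\ell\in\rH^1(\Q,T^d_\nu)$ that has $s_\ell(x^d_\ell)=1$ and satisfies the conditions of $\Sel_{P_d}(T^d_\nu)$ away from $\ell$.
\item The family $(x^d_\ell)_{\ell\in R}$ is free.
\item The matrix $\Psi=(u_{\ell'}(x^d_\ell))_{\ell,\ell'\in R}$ is alternating, and
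\[\Sel_{P_d\cup R}(T^d_\nu)\simeq\ker(\Psi\colon\cO_\nu^R\to\cO_\nu^R).\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H$ be the group obtained from $\Sel_{P_d}(T^d_\nu)$ by dropping the conditions at $R$. The group $\Sel_{P_d}(T^d_\nu)$ vanishes and is its own dual Selmer group. By Poitou--Tate duality, $(s_\ell)_{\ell\in R}\colon H\to\cO_\nu^R$ is an isomorphism. This proves (1), and shows that the $x^d_\ell$ form a basis of $H$.

For (2), the inertia group at $\ell\in R$ lies in $G_K$. It contains an element on which $x^d_\ell$ takes the value $w_1$ times a unit, while the other classes vanish on it. By Lemma \ref{le:algebra}, the joint image of $G_K$ contains the whole factor indexed by $\ell$.

For (3), apply reciprocity to $x^d_\ell$ and $x^d_{\ell'}$. By \eqref{eq:hyperbolic}, we get $u_{\ell'}(x^d_\ell)+u_\ell(x^d_{\ell'})=0$. This includes the case $\ell=\ell'$, so $\Psi$ is alternating, as $p$ is odd. Finally, $\Sel_{P_d\cup R}(T^d_\nu)$ is the common kernel on $H$ of the maps $u_{\ell'}$ with $\ell'\in R$.
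\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

\begin{proof}[Proof of Theorem \ref{th:main}]
Choose $\nu$ such that $\varpi^{\nu-1}M_d=0$ for all $d$. We may enlarge $m$, so we assume $m\geq\max\{b,m_0(\nu)\}$. Take $P_0$, $\ell_0$ and $P_d$ from Lemma \ref{le:kill}.

Let $r$ be a large integer with $|P_0|+1+r\equiv\epsilon_d-r_d(f)\pmod2$. By hypothesis, this condition does not depend on $d$. Put $I_d=\{0,1,\dots,r\}$ if $P_d=P_0$, and $I_d=\{1,\dots,r\}$ otherwise. Then
\[|I_d|=|P_0|+1+r-|P_d|\equiv\epsilon_d\pmod2.\]
As $r$ is large, we can write $M_d$ as a sum of exactly $(|I_d|-\epsilon_d)/2$ modules $\cO/\varpi^e$ with $0\leq e<\nu$. Let $\Psi^d$ be the block diagonal matrix indexed by $I_d$ that has one block $\left(\begin{smallmatrix}0&\varpi^e\\-\varpi^e&0\end{smallmatrix}\right)$ for each summand, and one further block $(0)$ if $\epsilon_d=1$. Its kernel over $\cO_\nu$ is $\cO_\nu^{\epsilon_d}\oplus M_d\oplus M_d$.

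We choose new positive primes $\ell_1,\dots,\ell_r$ in turn. Suppose that $\ell_0,\dots,\ell_{j-1}$ have been chosen. For every $d$, the classes $x^d_{\ell_i}$ with $i\in I_d$ and $i<j$ form a free family by Lemma \ref{le:matrix} (2). By Lemma \ref{le:chebotarev}, we can choose $\ell_j$ such that
\[u_{\ell_j}(x^d_{\ell_i})=\Psi^d_{ij}\qquad\text{for all }d\in\cD\text{ and all }i\in I_d\text{ with }i<j.\]

Put $Q^+=P_0\cup\{\ell_0,\dots,\ell_r\}$. For $R=Q^+\setminus P_d$, the matrix of Lemma \ref{le:matrix} (3) agrees with $\Psi^d$ above the diagonal. Both are alternating, so they are equal. Let $g$ be the newform that Theorem \ref{th:raising} attaches to $Q^+$. It satisfies (1) and (2), and Proposition \ref{pr:compare} gives
\[\Sel_d(g)[\varpi^\nu]\simeq\cO_\nu^{\epsilon_d}\oplus M_d\oplus M_d.\]

By \eqref{eq:flach}, we can write $\Sel_d(g)\simeq(E/\cO)^{r_d(g)}\oplus M'\oplus M'$. Let $q$ be the number of cyclic summands of $M'$ of length at least $\nu$. Counting summands isomorphic to $\cO_\nu$ in $\Sel_d(g)[\varpi^\nu]$, we find $r_d(g)+2q=\epsilon_d\leq1$. Thus $q=0$ and $r_d(g)=\epsilon_d$. Comparing the remaining summands gives $M'\simeq M_d$, which proves (3).

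The level of $g$ has more than $r$ prime factors. Letting $r$ grow, we obtain infinitely many forms.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:main}]
Let $f$ be the newform of the elliptic curve $y^2+y=x^3-x$, whose conductor and discriminant are $37$, and take $\cO=\Z_p$. The representation $\rho_f\bmod p$ is surjective for every $p$ \cite[5.5.6]{Ser72}. For $p\geq5$, this implies Assumption \ref{as:image}, since no proper closed subgroup of $\SL_2(\Z_p)$ surjects onto $\SL_2(\F_p)$. For $p=3$, the image of inertia at $37$ is the full group of transvections along some primitive vector. A suitable conjugate is the full group along a vector that is independent of the first modulo $3$, and these two groups generate $\SL_2(\Z_3)$.

Apply Theorem \ref{th:main} with $M_1=M$ and $\epsilon_1=0$. We obtain infinitely many newforms $g$ of weight two, with distinct square-free levels, such that $\Sel_1(g)\simeq M\oplus M$. The embedding of the coefficient field of $g$ into $\Q_p$ defines a prime $\mathfrak{p}$ with completion $\Q_p$. In the isogeny class of abelian varieties attached to $g$, choose $A$ with an action of the full ring of integers. As $A$ is semistable, all of its endomorphisms are defined over $\Q$ \cite{Rib75}, so it is absolutely simple.

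By \cite[Example 3.11]{BK90}, the group $\Sel_1(g)$ is the classical $\mathfrak{p}^\infty$-Selmer group of $A$. Since it is finite, $A(\Q)$ is finite and $\Sha(A/\Q)[\mathfrak{p}^\infty]\simeq\Sel_1(g)\simeq M\oplus M$.
\end{proof}

\end{document}
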